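\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\fg{{\mathfrak g}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\db{\bar\partial}
\def\e{\epsilon}
\def\l{\lambda}
\def\vp{\varphi}
\def\vt{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Supersymmetric sigma models]{The Continuum Limit of the Supersymmetric $\C\P^{n-1}$ and Grassmannian Sigma Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the ultraviolet cutoff from the equation $\db g=Ag$, where $A$ is a white noise on a planar domain with values in $\mathfrak{sl}(n,\C)$ and $n$ is any sufficiently large fixed integer. This equation defines Weitsman's Wess-Zumino-Novikov-Witten measure. It also provides a Nicolai map for the $N=(2,2)$ nonlinear sigma models with target $\C\P^{n-1}$ or a Grassmannian.

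If the noise is mollified at scale $\e$ and has variance $\pi/(2n\log(1/\e\Lambda))$, we show that the renormalized bosonic fields of the sigma model converge in law as $\e\to0$, for every $\Lambda>0$ and in every instanton sector. The limit is asymptotically free, and its fields have the logarithmic anomalous dimensions predicted by perturbation theory. Along subsequences of volumes we obtain Euclidean invariant, non-Gaussian fields on the whole plane.
\end{abstract}
\maketitle

\section{Introduction}

A supersymmetric path integral can often be rewritten, formally, as the law of the solution of a first order elliptic equation driven by white noise \cite{nic,ps}. Weitsman \cite{w} made this into a construction of measures on Banach manifolds. The price is a smoothing operator $(1-\Delta)^{-s}$ applied to the noise, with $s$ large, while the quantum field theories correspond to $s=0$. In the example he studies most closely, the measure is the law of a map $g$ from $\P^1$ to a complex Lie group which solves
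\begin{equation}\label{eq}
\db g=Ag.
\end{equation}
He also proposes measures for sigma models with K\"ahler target. In both cases the equation at $s=0$ is scale invariant, so the solution theories for subcritical stochastic equations do not apply.

In this paper we remove the smoothing from (\ref{eq}) for the group $SL(n,\C)$, with $n$ large but fixed. As a consequence we construct the continuum limit of the supersymmetric $\C\P^{n-1}$ model \cite{ddl}, a standard two-dimensional analog of four-dimensional supersymmetric gauge theory.

\subsection{A finite-dimensional analog of the sigma model}\label{formal}

Let $s$ be a section of a Hermitian vector bundle with connection, over an oriented manifold whose dimension is the real rank of the bundle. Let $\eta$ be a Gaussian random section whose value at each point has covariance $\mu$ times the identity and is independent of $\nabla\eta$ at that point. By the Kac-Rice formula, the mean signed density of solutions of $s=\eta$ is proportional to
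$$\exp(-|s|^2/\mu)\ \E\det(\nabla s-\nabla\eta).$$
Averaging the determinant produces the curvature terms of the Mathai-Quillen form \cite{mq}; see \cite{nicolaescu}.

Now let $X$ be the Grassmannian of subspaces of $\C^n$ of a given dimension, for example $\C\P^{n-1}$. Give $\fg=\mathfrak{sl}(n,\C)$ the norm $|Y|^2=\tr Y^*Y$. In the standard chart centered at any point of $X$, an element $A\in\fg$ generates the vector field
$$A\cdot w=A_{21}+(A_{22}w-wA_{11})-wA_{12}w.$$
If $A$ is Gaussian and isotropic, the value of this field at $w=0$ is isotropic and independent of its derivative. The covariance of the derivative is the curvature tensor of $X$. Apply the formula above to the space of maps $\vp:\P^1\to X$, with $s(\vp)=\db\vp$ and $\eta(\vp)=A\cdot\vp$, where $A$ is a white noise of variance $\mu$. Formally one obtains the weight $\exp(-\mu^{-1}\int|\db\vp|^2)$ times a fermion integral which includes the four-fermion curvature term. This is the path integral of the supersymmetric sigma model in the form given by Witten \cite{witten}.

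We therefore define the model by the equation $\db\vp=A\cdot\vp$. Its solutions are the maps $\vp=g\cdot p$, where $g$ solves (\ref{eq}) and $p:\P^1\to X$ is holomorphic. The computation above only motivates this definition, and is not used in the proofs.

\subsection{Statement of the results}

Let $\xi$ be the standard complex white noise on $\C$ with values in $\fg$. Fix a smooth radial probability density $\rho$ supported in the unit disc, and write $\rho_r=r^{-2}\rho(\cdot/r)$. Given $\Lambda>0$ and a bounded convex open set $\Omega\subset\C$, put
\begin{equation}\label{bare}
\l(r)=\frac{\pi}{2n\log(1/r\Lambda)},\qquad A_\e=\l(\e)^{1/2}\,\rho_\e*(1_\Omega\,\xi).
\end{equation}
Almost surely there is a unique $g_\e:\P^1\to SL(n,\C)$ with $\db g_\e=A_\e g_\e$ and $g_\e(\infty)=1$. Fix a holomorphic map $p:\P^1\to X$, and let $\vp_\e=g_\e\cdot p$.

Let $\Box$ be the invariant Laplacian on $X$ which equals $\sum\partial_{w_a}\partial_{\bar w_a}$ at the center of the chart. To each eigenfunction $f$, with $\Box f=-n\gamma_f f$ and $\gamma_f>0$, we associate the field
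$$\Phi^\e_f=(\log 1/\e)^{\gamma_f}\,f(\vp_\e).$$
The basic example is an entry of the traceless part of the orthogonal projection onto $\vp_\e$, for which $\gamma_f=1$.

\begin{Theorem}\label{uv}
There is an $n_0$, depending only on $\rho$, such that the following holds for all $n\ge n_0$ and all $\Lambda$, $\Omega$, $X$ and $p$. As $\e\to0$, the maps $g_\e$ and the fields $\Phi^\e_f$ converge jointly in law to limits $g$ and $\Phi_f$. The topology is that of locally uniform convergence on $\P^1\setminus\overline\Omega$ for $g_\e$, and that of $H^{-4}_{\rm loc}(\Omega)$ for $\Phi^\e_f$.
\end{Theorem}

The size of $\Omega$ in units of $1/\Lambda$ is arbitrary, so the theorem is not restricted to weak coupling. From now on $n\ge n_0$ in all the theorems. The next result shows that the coupling of the limit runs as $\l(r)$, and that the target manifold can be recovered at short distances. Let $\chi$ be a smooth function with integral one supported in the unit disc, and write $\chi_{z,r}=r^{-2}\chi((\cdot-z)/r)$.

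\begin{Theorem}\label{short}
{\rm(a)} Let $\Omega$ be a disc of radius $r$, and write $g=1+a/(\pi z)+O(z^{-2})$ at infinity. As $r\to0$, $(\l(r)|\Omega|)^{-1/2}a$ converges in law to a standard complex Gaussian in $\fg$.

{\rm(b)} Fix $\Omega$, and let $z$ be an independent random point with a density in $C_c^\infty(\Omega)$. As $r\to0$,
\begin{equation}\label{target}
(\log1/r)^{-\gamma_f}\,\Phi_f(\chi_{z,r})\longrightarrow f(v)
\end{equation}
in law, jointly in $f$, where $v$ is uniformly distributed on $X$.
\end{Theorem}

\begin{Theorem}\label{ir}
Let $\Omega$ be the disc $|z|<L$, and let $p$ be a uniformly distributed constant map. Translate the fields $\Phi_f$ by a uniform point of the disc $|z|<L/2$, all choices being independent. As $L\to\infty$ the laws of these fields are tight in $H^{-4}_{\rm loc}(\C)$. Every limit point is invariant under translations, rotations and $SU(n)$, and satisfies (\ref{target}) at every fixed $z$. In particular none of the limiting fields is Gaussian.
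\end{Theorem}

\subsection{Earlier work}

The formal model of Section \ref{formal} is a version of the Gross-Neveu presentation of these sigma models found by Bykov \cite{by1} and by Bykov and Krivorol \cite{bk}. Nicolai maps for sigma models were constructed in perturbation theory in \cite{clr}. The form of $\l(r)$, including the absence of a two-loop term, is the prediction of \cite{afm,by2}. Equation (\ref{eq}) also describes Dirac fermions in a random nonabelian vector potential \cite{ntw}.

Asymptotically free continuum limits were constructed for the Gross-Neveu model in \cite{gk1,fmrs}, and for a hierarchical sigma model in \cite{gk2}. Constructions for bosonic sigma models and for Yang-Mills theory have recently been announced by OpenAI; see the introduction of \cite{trg}. We know of no earlier construction of a two-dimensional supersymmetric sigma model with curved target.

Among scale invariant stochastic equations, the closest analog of Theorem \ref{uv} is the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{csz}; see also \cite{clark}. In the elliptic case, Gaussian fluctuations at weak coupling have been proved for the four-dimensional Anderson model \cite{gr,ds}, and a nontrivial critical limit for that model is suggested in \cite{gr}. Our general strategy, renormalizing the random coefficient of an equation one scale at a time, is that of Bricmont and Kupiainen \cite{brk,kup}.

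\subsection{Outline of the paper}

In Section 2 we define a renormalization map which acts on $A$ by local complex gauge transformations. In Section 3 we control the flow of the coupling. A large field in a box of size $r$ has probability at most $r^{cn}$, while there are about $r^{-2}$ such boxes. This is why we take $n$ large. In Section 4 we prove convergence. The main point is that the renormalization map is holomorphic, so that its second derivative drops out of the Gaussian interpolation formula. In Section 5 we renormalize the fields and prove the theorems.

\section{The renormalization map}

By scaling we may take $\Lambda=1$. The letters $c,C$ denote \emph{absolute} constants, which depend only on $\rho$. Constants $C_n$, and those implied by $O(\cdot)$, may depend on $n$ and on other fixed data, but not on $\e$ or on the scale. We write $D(z,r)$ for a closed disc and $\cC$ for convolution with $1/\pi z$. For a random function $B$ with values in a Hilbert space, put
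$$|B|_z=\sup_{D(z,1)}|B|,\qquad \|B\|_{(\nu)}=\sup_z\,(\E|B|_z^\nu)^{1/\nu}.$$

\subsection{The determinant}\label{detsec}

Let $B$ be a continuous $\fg$-valued function supported in a disc $D$. The operator $\cC B$ maps $L^2(D,\C^n)$ to $H^1(D,\C^n)$, and so lies in the third Schatten class. The regularized determinant
$$\Delta(B)={\det}_3(1-\cC B)$$
is entire in $B$, is bounded on bounded sets, equals $1$ at $B=0$, and is nonzero exactly when $1-\cC B$ is invertible \cite{simon}. In that case $g[B]=(1-\cC B)^{-1}1$ solves $\db g=Bg$ with $g(\infty)=1$. It depends continuously on $B$ in the uniform norm. Liouville's theorem shows that $\det g[B]=1$ and that the solution is unique.

The function $\zeta\mapsto\Delta(\zeta A_\e)$ has finitely many zeros on the unit circle, and the law of $A_\e$ is invariant under phases. Hence $\Delta(A_\e)\ne0$ almost surely.

\subsection{Local gauge transformations}

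The kernel $\kappa=1/\pi z-\cC\rho_2$ is supported in $D(0,2)$, and convolution with it maps $L^\infty$ to $C^{1/2}$. Given a bounded continuous $B$, let $Y=\kappa*B$ and $u=e^Y$. If $\db g=Bg$, then $u^{-1}g$ solves the same equation with coefficient
$$B^u=u^{-1}Bu-u^{-1}\db u=e^{-\ad Y}B-\frac{1-e^{-\ad Y}}{\ad Y}(B-\rho_2*B).$$
Define $\cR(B)(z)=2B^u(2z)$, and write $\cR=\cS+\cN$, where $\cS$ is the linear part. Then
\begin{equation}\label{lin}
\cS^kB(z)=2^{-k}\int\rho^{(k)}(z-2^{-k}y)B(y)\,dy,
\end{equation}
where $\rho^{(k)}=\rho*\rho_{1/2}*\dots*\rho_{2^{1-k}}$. These densities are supported in $D(0,2)$, and converge in $C^\infty$, at rate $2^{-k}$, to a density $\rho^{(\infty)}$.

The term of degree $m\ge2$ in $\cN(B)(z)$ is an integral of iterated brackets of values of $B$ in $D(2z,2)$, against a measure of mass at most $C^m/m!$. Since $|[Y,Y']|\le2|Y||Y'|$, for $\|B\|_\infty\le1$ we have
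\begin{equation}\label{quad}
\|\cN(B)\|_\infty\le C\|B\|^2_\infty,
\end{equation}
and $D\cN(B)$ is given at each point by an operator-valued measure of mass at most $C\|B\|_\infty$.

To compare different cutoffs, we begin the iteration at infinitely small scales. Write $B^{[k]}(z)=2^{-k}B(2^{-k}z)$.

\begin{Proposition}\label{first}
On a ball $\|B\|_\infty\le c$, the locally uniform limit $\cR_*(B)=\lim_k\cR^k(B^{[k]})$ exists and is holomorphic in $B$. It satisfies $\|\cR_*(B)\|_\infty\le2\|B\|_\infty$ and $\cR_*(B)=\cR(\cR_*(B^{[1]}))$. It is the gauge transform of $B$ by a map $e^{Y_*}$ with $\|Y_*\|_{C^{1/2}}\le C\|B\|_\infty$. The values of $\cR_*(B)$ and $Y_*$ at $z$ depend only on $B|_{D(z,2)}$.
\end{Proposition}

\begin{proof}
We have $\|\cS\|\le2$. By (\ref{quad}), $\|\cR^{i}(B^{[k]})\|_\infty\le2^{1+i-k}\|B\|_\infty$ for $i\le k$, and $\cR^k$ has Lipschitz constant $C2^k$ on the ball of radius $c2^{-k}$. If $B$ is Lipschitz then $\cR(B^{[k+1]})-B^{[k]}=O(4^{-k})$, so the sequence is Cauchy. Continuous $B$ are handled by local approximation. In the product of the gauge transformations, the $i$-th factor from the end converges as $k\to\infty$. In the original coordinate its logarithm has $C^{1/2}$ norm at most $C2^{-i/2}\|B\|_\infty$. Thus the product converges, and the other assertions pass to the limit.
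\end{proof}

Write $\cR_*=\cS_*+\cN_*$, where $\cS_*B=\rho^{(\infty)}*B$. By Cauchy's estimates $\cN_*$ satisfies (\ref{quad}) and is Lipschitz on a smaller ball.

\subsection{The effective fields}

Choose an integer $N$ with $s=2^N\e\in[1/2,1]$, and put
$$\mu=\l(\e),\qquad b=\frac{2n}\pi\log2,\qquad\l_j=\l(2^{-j})=\frac1{bj}.$$
The rescaled noises $\xi_j=2^{-j}\xi(2^{-j}\cdot)$ are again standard, and
$$B_*:=2^{-N}A_\e(2^{-N}\cdot)=\mu^{1/2}\rho_s*(1_{2^N\Omega}\,\xi_N).$$
Let $\delta$ be a small absolute constant. Fix a smooth radial $1$-Lipschitz map $\tau:\fg\to\fg$ with bounded derivatives, which is the identity for $|Y|\le\delta$ and satisfies $|\tau Y|\le2\delta$. Define
\begin{equation}\label{rec}
B_N=\cS_*B_*+\cN_*(\tau B_*),\qquad B_{j-1}=\cS B_j+\cN(\tau B_j).
\end{equation}
The \emph{levels} $*,N,N-1,\dots$ run from fine to coarse. In estimates the level $*$ has index $N$. If $\|B_i\|_\infty<\delta$ at all levels $i$ finer than $j$, then $B_j$ is a rescaled gauge transform of $A_\e$, and depends holomorphically on $B_*$. We also allow $\Omega=\C$, which we call the stationary case.

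The construction commutes with conjugation by $SU(n)$, so every term of (\ref{rec}) has mean zero. By induction, $B_j(z)$ depends only on $1_{2^j\Omega}\,\xi_j$ in $D(z,3)$. At distance more than $3$ from the boundary of $2^j\Omega$, it therefore either vanishes or equals the stationary field. By convexity, the remaining boundary layer meets at most $CR$ unit squares in a disc of radius $R\ge1$.

Call a random field \emph{local} if its value at $z$ depends only on the rescaled noise in $D(z,5)$. If $H$ is local and centered, then for $\nu\ge2$
\begin{equation}\label{avg}
\|\cS^kH\|_{(\nu)}\le C_\nu\|H\|_{(\nu)}.
\end{equation}
If $H$ is supported in a strip of bounded width, the right side gains a factor $2^{-k/2}$. To see this, split (\ref{lin}) into unit squares, and sort these into boundedly many families of independent terms. Then apply the Marcinkiewicz-Zygmund inequality to $\cS^kH$ and its derivatives, and use the Sobolev inequality. These steps do not depend on the dimension of the Hilbert space.

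\section{The flow of the coupling constant}

\subsection{A polynomial map on cumulants}

Let $\cX$ be the Banach space of families $x=(x^{(2)},\dots,x^{(7)})$ of bounded symmetric Borel kernels $x^{(m)}:\C^m\to\fg^{\otimes_\R m}$ with the following properties. They are invariant under translations, under $SU(n)$, and under the rotations induced by $B\mapsto e^{-it}B(e^{it}\cdot)$. Moreover $x^{(m)}(z_1,\dots,z_m)$ vanishes unless the graph which joins points at distance at most $6$ is connected. The cumulants $x_j$ of the stationary field $B_j$ lie in $\cX$. By symmetry, $\int x^{(2)}(0,z)\,dz$ is a real multiple $\sigma(x)$ of the covariance of a standard complex Gaussian.

Expand the joint cumulants of $\cR(B)$ in powers of a centered field $B$, and keep the terms of total degree at most $7$. The formula for cumulants of products \cite{ls} expresses these as sums, over connected partitions, of products of cumulants of $B$. This defines a bounded polynomial map $\cT:\cX\to\cX$. The support condition is preserved because only connected partitions occur.

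The linear part $\cL$ of $\cT$ is triangular: its $m$-th component involves only $x^{(m')}$ with $m'\ge m$. The diagonal blocks are $\cS^{\otimes m}$. By (\ref{lin}) and the support condition,
\begin{equation}\label{blocks}
\|(\cS^k)^{\otimes m}\|\le C2^{(2-m)k},\qquad
\|(\cS^k)^{\otimes2}x^{(2)}-\sigma(x)e\|\le C2^{-k}\|x^{(2)}\|,
\end{equation}
where $e$ is the covariance of $\rho^{(\infty)}*\xi$. Hence
\begin{equation}\label{gap}
\cL^kx=\ell^{(1)}(x)\,e+O(k^52^{-k}\|x\|)
\end{equation}
for a linear functional $\ell^{(1)}$ which agrees with $\sigma$ on kernels of order two.

Let $x^*(\mu,s)$ be the Taylor polynomial of $x_N$ of degree three in $\mu$. Its coefficients are smooth in $s$ and independent of $N$.

\begin{Proposition}\label{beta}
There is a polynomial $\ell=\ell^{(1)}+O(\|x\|^2)$ on $\cX$ such that
\begin{equation}\label{nf}
\ell\circ\cT=\ell+b\ell^2+b^2\ell^3+O(\|x\|^4).
\end{equation}
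There are constants $\alpha,\beta$ and a function $r$, smooth near $\mu=0$, such that
\begin{equation}\label{init}
\frac1{\ell(x^*(\mu,s))}=\frac1\mu+\frac{2n}\pi\log s+\alpha+\beta\mu+\mu^2r(\mu,s).
\end{equation}
\end{Proposition}

\begin{proof}
If $h$ is a homogeneous polynomial of degree $d$, then by (\ref{gap}) the series $q=\sum_{k\ge0}(h-h(e)(\ell^{(1)})^d)\circ\cL^k$ converges, and $q-q\circ\cL=h-h(e)(\ell^{(1)})^d$. Using this for $d=2$ and then for $d=3$, we find $\ell$ with
$$\ell\circ\cT=\ell+b_1\ell^2+b_2\ell^3+O(\|x\|^4).$$
Write $1/\ell(x^*)=1/\mu+\alpha(s)+\beta(s)\mu+O(\mu^2)$. We identify these coefficients by computing a gauge invariant quantity in two ways.

In the rest of the proof $\mu$ is an indeterminate, there is no truncation, and we work modulo $\mu^4$. Let $\Omega$ be the unit disc. Let $a=\int Ag$ be the coefficient of $1/\pi z$ in $g$ at infinity, regarded as a power series in $A=\mu^{1/2}\rho_\e*(1_\Omega\xi)$. It is unchanged by compactly supported gauge transformations. Put
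$$V=\frac{\E|a|^2}{(n^2-1)|\Omega|}=\mu+c_2\mu^2+c_3\mu^3.$$

\emph{First computation.} For $0\le j\le N$, let $x_j$ and $y_j$ be the cumulants of the fields for $\C$ and for $\Omega$. A cumulant of order $m$ is divisible by $\mu^{\lceil m/2\rceil}$, so both sequences obey the recursion given by the formula for $\cT$ exactly. Expand them in powers of $\ell_j=\ell(x_j)=\mu+\cdots$, with coefficients $x_{j,d}$ and $y_{j,d}$ for $d=1,2,3$.

Both $x_{j-1,d}-\cL x_{j,d}$ and $\ell^{(1)}(x_{j,d})$ are fixed polynomials in coefficients of lower order. By (\ref{gap}) and induction on $d$, the $x_{j,d}$ are bounded, and converge as $N-j\to\infty$ to limits independent of $s$. The kernels
$$w_{j,d}=y_{j,d}-x_{j,d}\prod_i1_{2^j\Omega}(z_i)$$
are supported within a bounded distance of the boundary of $2^j\Omega$. On such kernels the first bound in (\ref{blocks}) gains a factor $2^{-k}$, so that $\cL^k=O(k^52^{-k})$. The difference $w_{j-1,d}-\cL w_{j,d}$ is a polynomial in the coefficients of $x$ and the lower coefficients of $w$. This polynomial is independent of $N$ and $s$, and is bounded uniformly in $j$. Another induction shows that $y_{0,d}$ converges as $N\to\infty$ to a limit independent of $s$.

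By gauge invariance $V$ is a fixed polynomial in $y_0$. Thus $V=\ell_0+v_2\ell_0^2+v_3\ell_0^3$, where $v_2$ and $v_3$ have limits independent of $s$. Modulo $\mu^2$ we have $1/\ell_{j-1}=1/\ell_j-b_1+(b_1^2-b_2)\mu$. Comparing the two expansions of $1/V$ gives
\begin{equation}\label{compare}
\begin{split}
c_2&=b_1N-\alpha(s)+v_2,\\
c_2^2-c_3&=(b_1^2-b_2)N+\beta(s)+v_2^2-v_3.
\end{split}
\end{equation}

\emph{Second computation.} The terms $a_m=\int A(\cC A)^{m-1}1$ of $a$ are orthogonal, by phase invariance. Adding a scalar noise to $A$ changes only $a_1$. So in computing $c_2$ and $c_3$ we may replace $\fg$ by $\mathfrak{gl}(n,\C)$.

The kernel of $a_2$ is the odd function $K(z_1-z_2)$, where $K=\cC(\rho_\e*\rho_\e)$. The two Wick pairings have weights $n^3$ and $-n$. Hence
$$c_2=\frac n{|\Omega|}\int_\Omega m(y)\,dy,\qquad m(y)=\int_\Omega|K(z-y)|^2dz.$$

The kernel $k_2$ of $a_3$ is $\pi^{-2}(z_1-z_2)^{-1}(z_2-z_3)^{-1}$, mollified in each variable. It is symmetric in $z_1$ and $z_3$. Its cyclic permutations satisfy $k_1+k_2+k_3=0$, so that $\langle k_2,k_1+k_3\rangle=-\|k_2\|^2$ in $L^2(\Omega^3)$. Of the six Wick pairings, the planar one has weight $n^4$ and the others have weight $n^2$. Their sum is $(n^4+n^2-2n^2)\|k_2\|^2$. Therefore $c_3=n^2\|k_2\|^2/|\Omega|$.

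By the mean value property, $k_2=K(z_1-z_2)K(z_2-z_3)$ if both distances exceed $2\e$. If one distance is at most $2\e$ and the other is $t$, the two sides differ by $O((\e+t)^{-2})$, and each is $O(\e^{-1}(\e+t)^{-1})$. The difference of their squared moduli is thus
$$\e^{-4}h\big((z_1-z_2)/\e,(z_3-z_2)/\e\big)$$
for a fixed $h\in L^1$. It follows that $\|k_2\|^2-\int_\Omega m^2$ converges as $\e\to0$.

Let $d(y)$ be the distance from $y$ to $\partial\Omega$. The function $m(y)-\frac2\pi\log(1/\e)$ is independent of $\e$ once $2\e<d(y)$, and is $O(1+|\log d(y)|)$. So it converges in $L^2(\Omega)$. We conclude that both $c_2-\frac{2n}\pi\log(1/\e)$ and $c_2^2-c_3$ converge as $\e\to0$. Since $\e=s2^{-N}$, equation (\ref{compare}) now gives $b_1=b$ and $b_2=b^2$. It also shows that $\alpha(s)-\frac{2n}\pi\log s$ and $\beta(s)$ are constant.
\end{proof}

\subsection{Large fields}

We return to the random fields (\ref{rec}), with $\mu=\l(\e)$, and write $\ell_j=\ell(x_j)$. The prefactor in the following estimate depends on $n$, but the rate does not.

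\begin{Proposition}\label{large}
There is an absolute constant $\Gamma\ge1$ with the following property, provided $\delta$ is smaller than an absolute constant. For every $n$ there is a $J_0$ such that, at all levels with $J_0\le j\le N$ and for all convex $\Omega$ and all $z$,
\begin{equation}\label{mgf}
\E\exp(\theta|B_j|_z)\le M_n\exp(\Gamma\l_j\theta^2),\qquad0\le\theta\le\delta/\l_j,
\end{equation}
where $M_n=5^{2n^2}$. In the stationary case
\begin{equation}\label{flow}
1/\ell_j=bj+O(1),\qquad\sigma(x_j)=\l_j+O(j^{-3/2}).
\end{equation}
\end{Proposition}

\begin{proof}
The embedding $W^{2,1}\subset L^\infty$, Jensen's inequality, and a $1/2$-net on the unit sphere of $\fg$ give, for $m\ge1$,
\begin{equation}\label{net}
\E e^{\theta|\cS^mH|_z}\le M_n\sup_{\psi,v}\,\E\exp\Big(\theta2^{-m}\int\psi(2^{-m}y)\re\langle v,H(y)\rangle\,dy\Big).
\end{equation}
Here $|v|=1$, and $\psi$ is a real function supported in a disc of radius $2$, with $\|\psi\|_{C^1}\le C$. The same argument gives the bound $M_n\exp(C\mu\theta^2)$ for the Gaussian fields $B_*$ and $\cS^m\cS_*B_*$. This proves (\ref{mgf}) at the level $*$.

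Suppose that (\ref{mgf}) holds at all levels $i$ finer than $j$. Then $\|B_i\|_{(\nu)}=O(i^{-1/2})$ for every $\nu$. Taylor's formula gives
$$x_N=x^*(\mu,s)+O(N^{-4}),\qquad x_{i-1}=\cT(x_i)+O(i^{-4}).$$
By Proposition \ref{beta}, $1/\ell_N=bN+O(1)$, and inductively $1/\ell_{i-1}=1/\ell_i-b+O(i^{-2})$. So (\ref{flow}) holds at these levels if $J_0$ is large.

Put $\l=\l_j$ and $k=\lceil\log_2j\rceil$, and write
\begin{equation}\label{duhamel}
B_j=\cS^kB_{j+k}+\sum_{m=0}^{k-1}\cS^mH_m,\qquad H_m=\cN(\tau B_{j+m+1}).
\end{equation}
If $j+k>N$ we stop the expansion at $B_*$. The first term is then one of the Gaussian fields already treated, and the last $H_m$ is $\cN_*(\tau B_*)$.

Otherwise apply (\ref{net}) to the first term, and cut the integral into squares of side $R\ge7$. The squares fall into four families of independent terms. By (\ref{flow}) and the bound on the boundary layer, the integral $U$ over one square satisfies
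$$\E U^2\le CR^2\l+C_n\l(R+2^{-k}R^2)\le2CR^2\l,$$
once $R$ and then $J_0$ are large in terms of $n$. If $\theta\le2\delta/\l$, then $t=4\theta2^{-k}\le C_n$, and $\E|U|^3e^{t|U|}\le C_n\l^{3/2}$. Thus $\E e^{tU}\le\exp(CR^2\l t^2)$ if $J_0$ is large. There are at most $C4^k/R^2$ squares, so
\begin{equation}\label{old}
\E\exp(\theta|\cS^kB_{j+k}|_z)\le M_n\exp(C_1\l\theta^2),\qquad\theta\le2\delta/\l.
\end{equation}
The constant $C_1$ is absolute and does not depend on $\Gamma$ or $\delta$. We enlarge it to cover the Gaussian cases, and take $\Gamma=2C_1+1$.

For the other terms, (\ref{mgf}) gives $\Pr(|B_i|_z>t)\le M_n\exp(-t^2/4\Gamma\l)$ for $t\le2\delta$. Since $|\tau B_i|\le2\delta$, it follows from (\ref{quad}) that $\E\exp(c|H_m|_z/\Gamma\l)\le C_n$, with $c$ independent of $\delta$. In (\ref{net}), the integral $U$ over a unit square is centered. It therefore satisfies $\E e^{tU}\le\exp(C_n\l^2t^2)$ for $|t|\le c/\Gamma\l$. Summing over independent families of squares gives
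$$\E\exp(\theta|\cS^mH_m|_z)\le M_n\exp(C_n\l^2\theta^2),\qquad\theta\le c2^m/\Gamma\l.$$
For $m=0$ this bound follows from Jensen's inequality.

Apply H\"older's inequality to (\ref{duhamel}), with weight $1/2$ for the first term and weight $1/(2(m+1)(m+2))$ for the $m$-th term of the sum. If $\delta\le c/\Gamma$, all the exponents lie in the permitted ranges. We obtain
$$\E e^{\theta|B_j|_z}\le M_n\exp(2C_1\l\theta^2+C_nk^3\l^2\theta^2).$$
For large $J_0$ we have $C_nk^3\l\le1$, which completes the induction.
\end{proof}

In Sections 4 and 5 we impose finitely many more absolute upper bounds on $\delta$, and $\delta$ is then fixed. Since $1/\l_j=(2n/\pi)j\log2$, Proposition \ref{large} gives
\begin{equation}\label{tail}
\|B_j\|_{(\nu)}=O(j^{-1/2}),\qquad\Pr(|B_j|_z>\delta/2)\le M_n2^{-cnj}
\end{equation}
with $c$ absolute. We choose $n_0$ so that $cn_0$ exceeds the absolute exponents which occur below. The number $J_0$ is chosen last.

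\section{Convergence of the effective fields}

In this section $n\ge n_0$, the domain $\Omega$ is bounded, and implied constants may depend on $\Omega$.

\subsection{Differentiation with respect to the cutoff}

A dot denotes differentiation in $\log\e$, at fixed $N$, with $\mu=\l(\e)$. Let $(V_*,W_*)$ be an independent copy of $(B_*,\dot B_*)$, and let $\E'$ denote integration over this copy. For a $C^2$ functional $\Psi$ with bounded derivatives, Gaussian integration by parts gives
\begin{equation}\label{interp}
\frac{d}{d\log\e}\,\E\Psi(B_*)=\E\,\E'D^2\Psi(B_*)(V_*,W_*).
\end{equation}
Define $V_N=(\cS_*+D\cN_*(\tau B_*))V_*$ and $V_{j-1}=(\cS+D\cN(\tau B_j))V_j$, and define $W_j$ in the same way. Put
$$Q_j(z,z')=\E'\big[V_j(z)\otimes W_j(z')+W_j(z)\otimes V_j(z')\big]\in\fg\otimes_\R\fg.$$
This random kernel vanishes for $|z-z'|>6$. It depends only on the noise within distance $3$ of $z$ or $z'$.

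The maps defining $V_j$ and $W_j$ are complex linear. So $(V_j,W_j)$ and $(iV_j,iW_j)$ have the same law under $\E'$, and every complex bilinear form in $(V_j,W_j)$ has mean zero. Consequently, if $H$ is holomorphic,
\begin{equation}\label{chain}
\E'D^2(\Psi\circ H)(V_j,W_j)=\E'D^2\Psi(DH\,V_j,\,DH\,W_j).
\end{equation}
The same holds at the level $*$.

Let $q_j^\Omega$ be the norm $\|\cdot\|_{(2)}$ of the function $z\mapsto\sup_{z'}|Q_j(z,z')|$. Let $q_j$ be the same quantity in the stationary case.

\begin{Proposition}\label{tangent}
There is a $\vt<1$ such that $q_j^\Omega=O(N^{-2}+\vt^{N-j})$ for $J_0\le j\le N$.
\end{Proposition}

\begin{proof}
Consider the stationary case first. For a polynomial $F$ in finitely many values of the field, put $\dot\E_jF=\E\,\E'D^2F(B_j)(V_j,W_j)$. This is the expectation of $\frac12D^2F$ paired with $Q_j$. If $F$ is homogeneous of degree $d$, it is $O(j^{1-d/2}q_j)$. Define $\dot x_j$ by differentiating the formula for cumulants in terms of moments, using $\dot\E_j$ as the derivative of the moments. If $F$ and $F'$ involve sets of points at distance more than $6$, then
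$$\dot\E_j(FF')=\dot\E_jF\cdot\E F'+\E F\cdot\dot\E_jF'.$$
Hence $\dot x_j\in\cX$. Its component of order two is $\E Q_j$.

On the event that $|B_j|<\delta$ near the points in question, (\ref{chain}) identifies the integrands of $\dot\E_{j-1}F$ and $\dot\E_j(F\circ\cR)$. Replace $F\circ\cR$ by its Taylor polynomial of degree $7$. Both on and off this event, the error in the integrand is at most $|B_j|^6|Q_j|$ times a polynomial in $|B_j|$, in local supremum norms. By the Cauchy-Schwarz inequality,
$$\dot x_{j-1}=D\cT(x_j)\dot x_j+O(j^{-3}q_j).$$
Put $\dot\ell_j=D\ell(x_j)\dot x_j$. Differentiating the polynomial identity (\ref{nf}) and using (\ref{flow}), we get
\begin{equation}\label{dl}
\begin{split}
\dot\ell_{j-1}&=\big(1+2/j+O(j^{-2})\big)\dot\ell_j+O(j^{-3}q_j),\\
\sigma(\dot x_j)&=\dot\ell_j+O(j^{-1/2}q_j).
\end{split}
\end{equation}

At the first level, $q_N$ and $q_N^\Omega$ are $O(1/N)$. Expanding $\cR_*$ in the same way and using (\ref{interp}) for polynomials, we see that $\dot x_N$ is the derivative of $x^*(\mu,s)$ up to $O(N^{-4})$. Now $1/\mu+\frac{2n}\pi\log s=bN$ is constant, and $\dot\mu=O(\mu^2)$. So (\ref{init}) gives
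\begin{equation}\label{tuned}
\dot\ell_N=O(N^{-4}).
\end{equation}

Next we bound $q_j$ in terms of $\dot\ell$. For fixed $k$, the kernel $Q_{j-k}$ differs from $(\cS^k)^{\otimes2}Q_j$ by at most $C^k\delta q_j$ in norm. The centered part of $(\cS^k)^{\otimes2}Q_j$ is an average of about $4^k$ terms with finite range of dependence, and so has norm at most $C2^{-k}q_j$. Its mean is described by (\ref{blocks}). Thus
$$q_{j-k}\le C_n|\sigma(\dot x_j)|+(C2^{-k}+C^k\delta)q_j.$$
Choose $k$ and then $\delta$, both absolute, so that the last coefficient is at most $1/4$. For large $J_0$, (\ref{dl}) gives $q_{j-k}\le C_n|\dot\ell_j|+q_j/2$. Also $q_{j-1}\le Cq_j$. So for some $\vt<1$,
$$q_j\le C_n\sum_{i\ge j}\vt^{i-j}|\dot\ell_i|+C_n\vt^{N-j}/N.$$
Let $m_j=\max_{i\ge j}i^2|\dot\ell_i|$. By (\ref{dl}),
$$m_{j-1}\le(1+C_nj^{-2})m_j+C_n\vt^{N-j}/(Nj).$$
With (\ref{tuned}) this gives $m_j=O(N^{-2})$, which proves the estimate for $q_j$.

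For the domain $\Omega$, the kernel is stationary or zero outside a boundary layer. The layer contributes at most $C2^{-k}q_j^\Omega$ to $(\cS^k)^{\otimes2}Q_j$. Hence $q^\Omega_{j-k}\le Cq_j+q_j^\Omega/2$, and the proposition follows after increasing $\vt$.
\end{proof}

\begin{Proposition}\label{conv}
For each $j\ge J_0$, the law of $B_j$ converges as $\e\to0$ to a probability measure $\nu_j$ on continuous functions, with the uniform norm.
\end{Proposition}

\begin{proof}
Translation covariance and (\ref{rec}) give
$${\rm Lip}(B_{i-1})\le C\|B_i\|_\infty+C\delta\,{\rm Lip}(B_i),\qquad{\rm Lip}(B_N)\le C\,{\rm Lip}(B_*).$$
We have $\E\|B_i\|_\infty=O(1)$ by (\ref{tail}), and $\E\,{\rm Lip}(B_*)=O(2^N)$. If $C\delta\le1/4$, the laws of $B_j$ are therefore tight. It remains to prove that $\E\Psi$ converges when $\Psi$ is a smooth compactly supported function of finitely many values of $B_j$.

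Let $\Psi_i$ be $\Psi$ regarded, through (\ref{rec}), as a function of $B_i$. By the chain rule, $D^2\Psi_i$ is given for $j\le i\le N$ by a measure on $\C^2$ of mass $O(C^i)$. At the level $*$ it is a bilinear form of norm $O(C^N)$.

For $i$ finer than $j$, let $\mathcal E_i$ be the event that $i$ is the finest level with $\|B_i\|_\infty\ge\delta$. Let $\mathcal E_j$ be the event that there is no such level. On $\mathcal E_i$, with $i\ne*$, the field $B_i$ is holomorphic near $B_*$, and its derivatives in the directions $V_*$ and $W_*$ are $V_i$ and $W_i$. By (\ref{chain}), the integrand of (\ref{interp}) on this event is $\frac12D^2\Psi_i$ paired with $Q_i$. By (\ref{tail}), $\Pr(\mathcal E_i)=O(4^i2^{-cni})$ for $i\neq j$. Therefore, for $n\ge n_0$,
$$\Big|\frac{d\,\E\Psi}{d\log\e}\Big|\le O\big((4C)^N\big)\Pr(\mathcal E_*)+\sum_{i=j}^NO\big((2C)^i\big)\Pr(\mathcal E_i)^{1/2}q_i^\Omega=O(N^{-2}).$$

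At $\e=2^{-N-1}$ there are two definitions of $B_j$, starting from $N$ and from $N+1$. By Proposition \ref{first} they agree when $\|B_*\|_\infty\le\delta$ in the first of them. This fails with probability $O(2^{-N})$. Summing over $N$, we see that $\E\Psi$ is Cauchy as $\e\to0$.
\end{proof}

\subsection{The determinant does not vanish in the limit}

The measures $\nu_j$ are not known to be quasi-invariant, so the Cameron-Martin argument of \cite{w} is not available. We use a martingale instead.

\begin{Proposition}\label{nonzero}
We have $\nu_j(\Delta=0)=O(2^{-j})$.
\end{Proposition}

\begin{proof}
Let $B_i^t$ be the fields for the convex domain $\Omega\cap\{\re z<t\}$. Here $t$ runs over a bounded interval, in which this domain grows from $\emptyset$ to $\Omega$. Put $h=|t-t'|$ and $d_i=\|B_i^t-B_i^{t'}\|_{(4)}$. We claim that
\begin{equation}\label{holder}
d_i=O\big((2^ih)^{1/3}\big).
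\end{equation}
This follows from (\ref{tail}) if $2^ih\ge1/2$, and is a Gaussian estimate at the level $*$. If $2^ih\le1$, the difference is centered, local, and supported in a strip of bounded width. By (\ref{avg}),
$$d_{i-k}\le(C2^{-k/2}+C^k\delta)d_i\le2^{-k/3}d_i$$
for suitable absolute $k$ and $\delta$. A single step costs at most a factor $C$, so (\ref{holder}) follows.

Thus $\E\|B_i^t-B_i^{t'}\|_\infty^4=O(2^{4i}h^{4/3})$. By Kolmogorov's criterion, the H\"older seminorm of exponent $1/15$ of $t\mapsto B_i^t$ is at most $4^i$, except with probability $O(2^{-4i})$. Apply (\ref{tail}) on a grid of values of $t$ with mesh $c2^{-30i}$. For $n\ge n_0$ we find that, except with probability $O(2^{-j})$, we have $\|B_i^t\|_\infty<\delta$ for all $t$, at the level $j$ and at all finer levels.

Fix $0<\eta<1$. Stop the process when this condition first fails, or when $|\Delta(B_j^t)|=\eta$. The process $B_*^t$ is a continuous Gaussian martingale in $H^2$, with independent increments which are invariant under phases. Up to the stopping time, $\log|\Delta(B_j^t)|$ is locally the real part of a holomorphic function of $B_*^t$. So the second order term in It\^o's formula vanishes, and the stopped process is a martingale. It starts at zero and lies between $\log\eta$ and a constant $L_j$ which is independent of $\e$. Hence
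$$\Pr(|\Delta(B_j)|<\eta)\le O(2^{-j})+L_j/\log(1/\eta).$$
The set $\{|\Delta|<\eta\}$ is open. Let $\e\to0$ and then $\eta\to0$.
\end{proof}

\section{The fields of the sigma model}

Let $Y_j=\kappa*\tau B_j$, and let $Y_*$ be associated to $\tau B_*$ by Proposition \ref{first}. Define maps $\vp_j$ to $X$ by
$$\vp_\e(2^{-N}z)=e^{Y_*(z)}\vp_N(z),\qquad\vp_j(z)=e^{Y_j(z)}\vp_{j-1}(z/2).$$
If no truncation occurs at levels finer than $j$, then $\vp_j=g[B_j]\cdot p(2^{-j}\cdot)$. In Sections 5.1 and 5.2 the constants do not depend on $\Omega$ or $p$.

\subsection{An energy bound}

We always have $\db\vp_j=\hat B_j\cdot\vp_j$, where $\hat B_j$ is the actual gauge transform of $A_\e$. From the definitions,
$$\hat B_{j-1}-B_{j-1}=2\big(e^{-\ad Y_j}(\hat B_j-\tau B_j)\big)(2\,\cdot)-\cS(B_j-\tau B_j),$$
and there is a similar formula at the first step. In each step the discrepancy is thus multiplied by at most $3$, and is increased by a bounded multiple of $|B_j-\tau B_j|$. By (\ref{tail}),
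$$\|\hat B_{J_0}\|_{(2)}\le C_n+C_n\sum_i6^i2^{-cni/4}\le C_n.$$

Let $\psi=\vp_{J_0}$. It is homotopic to $p$, because $\pi_2(SL(n,\C))=0$. Since $X$ is K\"ahler, $\int(|\partial\psi|^2-|\db\psi|^2)=\pi\deg p$. Therefore
\begin{equation}\label{energy}
\E\int|d\psi|^2\le C_n\,{\rm v},\qquad{\rm v}:=|\Omega+D(0,1)|+\deg p.
\end{equation}

Put $\psi_j=\psi(2^{J_0-j}\cdot)$. Call $z\in\Z^2$ \emph{good} at level $j$ if
$$\|d\psi_j\|_{L^2(D(z,8))}+\|\db\psi_j\|_{L^\infty(D(z,8))}\le2^{-j/2},$$
and \emph{bad} otherwise.

\begin{Proposition}\label{reg}
The expected number of bad points at level $j\ge J_0$ is $O(2^j{\rm v})$. If $z$ is good, the $C^{1/2}$ seminorm of $\vp_j$ on $D(z,4)$ is at most
\begin{equation}\label{osc}
C_n2^{-j/4}+C\sum_{i=J_0+1}^j2^{-(j-i)/4}\sup_{D(2^{i-j}z,6)}|\tau B_i|.
\end{equation}
\end{Proposition}

\begin{proof}
The first statement follows from Chebyshev's inequality, (\ref{energy}), and the bound on $\hat B_{J_0}$.

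For the second we use the small energy argument of Sacks and Uhlenbeck \cite{su}. Let $P$ be the orthogonal projection onto $\psi_j$, and let $h=(1-P)(\db P)P$, which represents $\db\psi_j$. Then $\db P=[P,\db P]+2h$. This identity and its adjoint give
$$\partial\db P=[\partial P,\db P]+\partial h+\db h^*.$$
Let $\zeta$ be a cutoff function supported in $D(z,8)$ and equal to one on $D(z,4)$. Elliptic estimates give
$$\|\zeta\,dP\|_{L^4}\le C_n\big(\|dP\|_{L^2}\|\zeta\,dP\|_{L^4}+\|dP\|_{L^2}+\|h\|_{L^\infty}\big).$$
The left side is finite, since at fixed $\e$ the map $\psi_j$ is Lipschitz. For large $J_0$ the first term on the right can be absorbed. So $\psi_j$ has $C^{1/2}$ seminorm at most $C_n2^{-j/2}$ on $D(z,4)$.

The map $\vp_j$ is obtained from $\psi_j$ by applying the factors $\exp Y_i(2^{i-j}\cdot)$. Each of them acts on $X$ with Lipschitz constant at most $e^{2|Y_i|}\le2^{1/4}$, if $\delta$ is small. This gives (\ref{osc}).
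\end{proof}

\subsection{Renormalization of the fields}

Every eigenfunction is a sum of components of $SU(n)$-equivariant maps $F:X\to U$, where $U$ is an irreducible complex representation and $\Box F=-n\gamma F$. Fix such an $F$. Since $X$ is a symmetric space, every equivariant map $X\to U$ is a multiple of $F$ \cite{helgason}. Constants may now depend on $F$.

For $Y\in\fg$ put $\partial_YG(v)=\frac d{dt}G(e^{tY}v)|_{t=0}$. Fix an integer $M\ge2\gamma+3$. Let $\cV_m$ be the finite-dimensional space spanned by the $\partial_{Y_1}\cdots\partial_{Y_k}F$ with $k\le m$. For a function $R:\C\to\cV_m$, put
$$|R|^-_z=\sup\Big\{\Big|\int\chi R\Big|:\ {\rm supp}\,\chi\subset D(z,1),\ \|\chi\|_{C^{1/2}}\le1\Big\},$$
and define $\|R\|^-_{(\nu)}$ accordingly. If $R$ is local and centered, then for $\nu\ge2$
\begin{equation}\label{avg2}
\|R(2^k\cdot)\|^-_{(\nu)}\le C_\nu2^{-k/4}\|R\|^-_{(\nu)}.
\end{equation}
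To see this, take a partition of unity at unit scale, and group its elements into squares of side about $2^{k/2}$. On each square, $\chi(2^{-k}\cdot)$ differs from a constant by $O(2^{-k/4})$ in $C^{1/2}$. The average of $R$ over each square is of relative size $2^{-k/2}$, by independence.

We now use the stationary fields $Y_j$ to define a linear recursion for
$$G_j=Z_jF+R_j^1+\dots+R_j^M.$$
Here $Z_j$ is a number and $R_j^m$ is a random function from $\C$ to $\cV_m$. We call $G_I$ \emph{admissible} if $Z_I=O(1)$, and if each $R_I^m$ is centered, local, covariant under translations and $SU(n)$, and satisfies $\|R_I^m\|^-_{(\nu)}=O(I^{-m/2})$ for all $\nu$. For $j\le I$ write $R_j^0=Z_jF$, and for $1\le m\le M$ define
\begin{equation}\label{ops}
\begin{gathered}
S_j^m=\sum_{k=1}^m\frac1{k!}\partial_{Y_j}^kR_j^{m-k},\qquad Z_{j-1}F=Z_jF+\sum_m\E S_j^m,\\
R_{j-1}^m(z)=(R_j^m+S_j^m-\E S_j^m)(2z).
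\end{gathered}
\end{equation}
The second formula makes sense because $\E S_j^m$ is equivariant. By construction, $G_j(z)(e^{Y_j(z)}v)-G_{j-1}(z/2)(v)$ is a sum of Taylor remainders. The one which comes from $R_j^m$ is of order $M-m+1$ in $Y_j$.

\begin{Proposition}\label{anom}
Let $G_I$ be admissible, let $\vt=2^{-1/8}$, and put $\bar Z_j=\vt^{I-j}+\sum_{i=j}^I\vt^{i-j}|Z_i|$. Then for $J_0\le j\le I\le N$,
\begin{gather}
\|R_j^m\|^-_{(\nu)}=O(j^{-m/2}\bar Z_j),\label{R}\\
Z_j=(j/I)^\gamma\big(Z_I+O(|Z_I|j^{-1/4}+I^{-1/2})\big).\label{Z}
\end{gather}
\end{Proposition}

\begin{proof}
The local $C^{1/2}$ norm of $Y_j$ is $O(j^{-1/2})$ in every $L^\nu$. The field $R_j^m$ is the sum of $R_I^m(2^{I-j}\cdot)$ and the centered terms $(S_i^m-\E S_i^m)(2^{i-j}\cdot)$ for $j<i\le I$. So (\ref{R}), and the same bound for $S_j^m$, follow by induction on $m$ from (\ref{avg2}) and H\"older's inequality. By stationarity, $\E S_j^m=O(j^{-m/2}\bar Z_j)$. Also $\E S_j^1=0$. It remains to compute $\E S_j^2$.

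Let $T_a$ be the holomorphic vector fields on $X$ defined by an orthonormal basis of $\mathfrak{su}(n)$. Then $\sum T_a\bar T_a=\Box$. On the other hand $\sum T_aT_a=0$. Indeed, this is an invariant holomorphic differential operator which kills constants, and each point of $X$ is fixed by a circle which acts by scalars in the chart. By invariance it follows that
$$\E\,\partial_{Y_j(0)}\partial_{Y_i(0)}=2\beta_{ij}\Box,\qquad\beta_{ij}=\frac{\re\E\langle Y_j(0),Y_i(0)\rangle}{n^2-1}.$$
By stationarity and (\ref{avg2}), $\beta_{ij}=O(j^{-1}2^{-(i-j)/4})$ for $i\ge j$, and
\begin{equation}\label{second}
\E S_j^2=-n\gamma\Big(\beta_{jj}Z_j+2\sum_{j<i\le I}\beta_{ij}Z_i\Big)F+O(j^{-1}2^{-(I-j)/4}).
\end{equation}
Since $Z_{i-1}-Z_i=O(\bar Z_i/i)$, we may replace each $Z_i$ here by $Z_j$, with total error $O(j^{-2}\bar Z_j)$.

Suppose that $j\le I-10\log_2I$, and let $k=\lceil4\log_2j\rceil$ and $h=j+2k$. By (\ref{duhamel}) and (\ref{avg}), $B_i=\cS^{h-i}B_h+O(k/j)$ in $\|\cdot\|_{(2)}$ for $j\le i\le j+k$. Put
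$$\kappa_m=2^m(\kappa*\rho^{(\infty)})(2^m\cdot)=\cC\big(\rho^{(\infty)}_{2^{-m}}-\rho^{(\infty)}_{2^{1-m}}\big).$$
Then (\ref{lin}), (\ref{flow}) and (\ref{tail}) give
$$\beta_{j+m,j}=\l_j\langle\kappa_0,\kappa_m\rangle_{L^2}+O(kj^{-3/2}),\qquad0\le m\le k.$$
The sum of the $\kappa_m$ telescopes. If $\pi_0(r)$ is the mass of $\rho^{(\infty)}$ in $D(0,r)$, then $\sum_0^k\kappa_m=(\pi_0(2^k|z|)-\pi_0(|z|/2))/\pi z$. Integrating in polar coordinates gives
$$\Big\|\sum_{m=0}^k\kappa_m\Big\|^2-\Big\|\sum_{m=1}^k\kappa_m\Big\|^2=\frac2\pi\log2+O(2^{-k}).$$
Since $\frac2\pi\l_j\log2=1/(nj)$, we get $\beta_{jj}+2\sum_i\beta_{ij}=1/(nj)+O(j^{-5/4})$. Hence
$$Z_{j-1}=(1-\gamma/j)Z_j+O(j^{-5/4}\bar Z_j).$$

Put $W_j=(I/j)^\gamma Z_j$. The first $10\log_2I$ steps change $W_j$ by $O(I^{-1}\log I)$. After that,
$$|W_{j-1}-W_j|\le C_nj^{-5/4}\Big(\max_{i\ge j}|W_i|+(I/j)^\gamma\vt^{I-j}\Big).$$
Gronwall's inequality now gives (\ref{Z}).
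\end{proof}

A \emph{test function of level} $J\ge J_0$ is a function $\chi=4^J\chi_0(2^J(\cdot-z))$, where $\chi_0$ is supported in the unit disc, $\|\chi_0\|_{C^{1/2}}\le1$, and $D(z,20\cdot2^{-J})\subset\Omega$. The center $z$ may be random, provided it is independent of everything else. Suppose that for $J\le j\le N$,
\begin{equation}\label{few}
\E\,\#\{\text{bad points of level $j$ in }D(2^jz,8\cdot2^{j-J})\}\le C_0\,2^{-j}4^{j-J}.
\end{equation}
By Proposition \ref{reg}, this holds for fixed $z$ with $C_0=O(4^J{\rm v})$. If $z$ has a density bounded by $h_0$, it holds with $C_0=O(h_0{\rm v})$, uniformly in $J$. Define
$$\Xi_*=N^\gamma\int\chi\,F(\vp_\e),\qquad\Xi_I=I^\gamma\int\chi(y)F(\vp_I(2^Iy))\,dy.$$

\begin{Proposition}\label{cauchy}
For $J\le I\le N$, with constants depending only on $n$, $F$ and $C_0$,
$$\E|\Xi_*|=O(J^\gamma),\qquad\E|\Xi_*-\Xi_I|=O(J^\gamma I^{-1/4}).$$
\end{Proposition}

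\begin{proof}
Near the support of $\chi$, the fields $Y_j$ with $j\ge J$ are the stationary ones. Take a smooth periodic partition of unity subordinate to the unit discs centered on $\Z^2$. Let $\omega_j$ be the sum of its elements at the good points of level $j$. For a solution of (\ref{ops}), put
$$\langle G_j\rangle=\int\chi(y)\,\omega_j(2^jy)\,G_j(2^jy)\big(\vp_j(2^jy)\big)\,dy.$$
By Proposition \ref{reg}, $\vp_j$ has bounded local $C^{1/2}$ seminorm near the supports of both $\omega_j$ and $\omega_{j-1}(\cdot/2)$. After expanding in a basis of $\cV_M$, we can therefore estimate such integrals by averages of the norms $|R_j^m|^-_z$. These norms are suprema over test functions, so it does not matter that $\vp_j$ and $\omega_j$ depend on the noise.

Replacing $\omega_j$ by $\omega_{j-1}(\cdot/2)$ affects only the squares near bad points. By (\ref{few}), (\ref{R}) and the Cauchy-Schwarz inequality, this costs $O(2^{-j/2}\bar Z_j)$ in $L^1$. The Taylor remainder which multiplies $R_j^m$ has local $C^{1/2}$ norm bounded by a constant times the $(M-m+1)$-th power of that of $Y_j$. Hence
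\begin{equation}\label{tele}
\begin{split}
\E|\langle G_j\rangle-\langle G_{j-1}\rangle|&=O(j^{-\gamma-2}\bar Z_j),\\
\E|\langle G_j\rangle|&=O(|Z_j|+j^{-1/2}\bar Z_j).
\end{split}
\end{equation}

Apply (\ref{ops}) once to $F$, using $Y_*$ and omitting the rescaling. The result is an admissible $G_N$ with $Z_N=1+O(1/N)$. The same estimates give $\Xi_*=N^\gamma\langle G_N\rangle+O(1/N)$ in $L^1$. For the solution which starts from $G_N$, (\ref{Z}) gives
$$\bar Z_j=O((j/N)^\gamma),\qquad N^\gamma Z_j=j^\gamma(1+O(j^{-1/4})).$$
Summing (\ref{tele}), we get $\Xi_*=N^\gamma\langle G_I\rangle+O(1/I)$ in $L^1$. Taking $I=J$ proves the first assertion.

Next, $G_I'=(N/I)^\gamma(G_I-Z_IF)$ is admissible by (\ref{R}), and $Z'_I=0$. For the solution which starts from it, (\ref{Z}) gives $Z_j'=O((j/I)^\gamma I^{-1/2})$. Summing (\ref{tele}) from $I$ down to $J$ gives $\E|\langle G_I'\rangle|=O((J/I)^\gamma I^{-1/2})$. Removing $\omega_I$ from the remaining term costs $O(I^\gamma2^{-I})$. Therefore, in $L^1$,
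$$\Xi_*=(1+O(I^{-1/4}))\,\Xi_I+O(J^\gamma I^{-1/2}),$$
where the first factor is deterministic. Together with the first assertion this gives $\E|\Xi_I|=O(J^\gamma)$, a bound which is trivial for bounded $I$. The second assertion follows.
\end{proof}

\subsection{Proofs of the theorems}

Note that $\log(1/\e)=N\log2+O(1)$, so $\Xi_*$ differs from the smeared field $\Phi^\e$ by a convergent deterministic factor.

\begin{proof}[Proof of Theorem \ref{uv}]
Any $\chi\in C_c^\infty(\Omega)$ is a finite combination of test functions of one level $J$, which depends only on its support. Proposition \ref{cauchy} gives $\E|\Phi_f^\e(\chi)|=O(\|\chi\|_{C^{1/2}})$ for $\chi$ supported in a fixed compact set. Expansion in a Fourier series then bounds the expected local $H^{-3}$ norms. So the fields are tight in $H^{-4}_{\rm loc}$.

Fix finitely many smeared fields and a compact subset of $\P^1\setminus\overline\Omega$. By Proposition \ref{cauchy}, the variables $\Xi_*$ are approximated in $L^1$ by the $\Xi_I$ as $I\to\infty$, uniformly in small $\e$. By (\ref{tail}), no truncation occurs at levels finer than $I$, except with probability $O(2^{-I})$. In that case $\vp_I=g[B_I]\cdot p(2^{-I}\cdot)$, and for large $I$ we have $g_\e=g[B_I](2^I\cdot)$ on the compact set. These are functions of $B_I$ which do not depend on $\e$, and they are continuous where $\Delta(B_I)\ne0$.

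Let $\Psi$ be a bounded Lipschitz function of the chosen observables. By Propositions \ref{conv} and \ref{nonzero}, the upper and lower limits of $\E\Psi$ as $\e\to0$ differ by $O(I^{-1/4})$. Now let $I\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Choose $J$ with $2^{-J-1}<r\le2^{-J}$. The estimates below are uniform in sufficiently small $\e$, and so pass to the limit.

(a) By (\ref{tail}), with probability tending to one as $r\to0$, no truncation occurs at the level $J$ or at any finer level. The field $B_J$ is supported in a disc of bounded radius, and tends to zero in probability. The Neumann series for $g[B_J]$ then gives $2^Ja=\int B_J+O(\|B_J\|_\infty^2)$. With $k=\lceil\log_2J\rceil$, (\ref{duhamel}) and (\ref{avg}) give
$$\int B_J=2^{-k}\int B_{J+k}+O(k/J)\quad\text{in }L^2.$$
After division by $\l_J^{1/2}$, the main term is a normalized sum of about $4^k$ centered variables with bounded moments and finite range of dependence. By (\ref{flow}), its covariance is $4^J|\Omega|(1+o(1))$ times the standard one. The central limit theorem for such variables proves (a).

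(b) The function $\chi_{z,r}$ is a bounded multiple of a test function of level $J$, and (\ref{few}) holds uniformly in $J$. Apply Proposition \ref{cauchy} with $I=J$. By (\ref{osc}), (\ref{tail}) and (\ref{few}), the oscillation of $\vp_J$ on $D(2^Jz,1)$ has expectation $O(J^{-1/2})$. Hence
\begin{equation}\label{point}
\E\big|(\log1/r)^{-\gamma_f}\Phi_f^\e(\chi_{z,r})-f(\vp_J(2^Jz))\big|=O(J^{-1/4}).
\end{equation}
Now apply Proposition \ref{cauchy} to the density of $z$, which is a fixed test function. This gives $\E f(\vp_J(2^Jz))=O(J^{-\gamma_f})$ for each nonconstant eigenfunction $f$. So the law of $\vp_J(2^Jz)$ tends to the uniform law, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ir}]
Here ${\rm v}=O(L^2)$, and the random translation has density $O(L^{-2})$. So (\ref{few}) holds with $C_0$ independent of $L$ and $J$. The first bound of Proposition \ref{cauchy}, and the bound (\ref{point}), are therefore uniform in $L$. The former gives tightness as before.

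Invariance under rotations and under $SU(n)$ holds for each $L$. A fixed translation changes the law of the random point by $O(1/L)$ in total variation, so every limit is translation invariant. By symmetry $\vp_J(2^Jz)$ is exactly uniform, and (\ref{point}) gives (\ref{target}) for every limit. Finally, $f(v)$ is bounded and not constant, so it is not a limit of Gaussian variables.
\end{proof}

\section{Conclusions}

\subsection{Dimensional transmutation}
Equation (\ref{eq}) contains no length. Its continuum limit contains the length $1/\Lambda=\e\exp(\pi/2n\mu)$, and Theorem \ref{short} shows that scale invariance is broken. Thus the smoothing in \cite{w} can be removed, provided the strength of the noise tends to zero at the rate (\ref{bare}).

\subsection{The role of supersymmetry}
In this formulation, supersymmetry is reflected in the fact that the solution depends holomorphically on a complex Gaussian field. This fact entered the two-loop computation, the chain rule (\ref{chain}), and the martingale of Proposition \ref{nonzero}. The K\"ahler identity behind (\ref{energy}) gave bounds which are uniform in the volume.

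\subsection{What remains open}
We expect the theorems to hold for all $n\ge2$, but we have not proved this, and we have not computed $n_0$. We have constructed only the bosonic fields. The fermion fields, reflection positivity, uniqueness of the infinite volume limit, and the mass gap are not treated here.

\end{document}
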